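\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\DC}{\mathcal D}
\newcommand{\QC}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\KL}{KL}

\title{\bfseries Pointwise additive transversality of restricted digit sets in the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

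\begin{document}
\maketitle

\begin{abstract}
The resolution of Furstenberg's intersection conjecture gives sharp upper
bounds on the number of solutions to linear equations whose variables have
restricted digits in multiplicatively independent bases. We prove asymptotic
formulas for such equations, valid for every right hand side, in the presence
of one further summand taken from a pseudorandom set of arbitrarily small
positive dimension. The bases need not be large, and the dimension threshold
cannot be lowered. Consequences include the following, for every $\kappa\geq1$:
\begin{itemize}
\item every large integer is a sum of distinct powers of $3$, distinct powers
of $4$, and one $\kappa$th power;
\item there are infinitely many $n,x,y\geq1$ for which the central binomial
coefficients of index $n$, $n+x^\kappa$ and $n+y^\kappa$ are coprime to $3$,
$5$ and $7$, respectively.
\end{itemize}
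The main tool is an entropy inequality comparing sums of locally independent
digits with sums of independent ones.
\end{abstract}

\section{Introduction}

Questions that involve the digits of integers in several bases tend to be easy
to state and to stay open. Graham asked whether $\binom{2n}{n}$ is coprime to
$105$ infinitely often, or equivalently, whether infinitely many $n$ have all
their base-$p$ digits below $p/2$ for $p=3,5,7$. Pomerance \cite{P} observed
that the answer should be yes, because the three conditions have total
codimension $0.974\ldots<1$. On the additive side, a problem going back to
Burr, Erd\H{o}s, Graham and Li asks how many integers are sums of distinct
powers of $3$ and distinct powers of $4$; see \cite{BEGL,HM}.

For equations of this kind, fractal geometry provides upper bounds with the
correct exponent. These show that many right hand sides are attained, but they
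do not show that any prescribed one is. In this paper we establish the
following principle.
\begin{quote}\emph{If a linear system in restricted digit sets with independent
bases ought to have many solutions, then it has the expected number on average
over every translate of every pseudorandom set of positive dimension.}
\end{quote}

\subsection{Preview of the main results}

A \emph{base-$r$ restricted digit set} is the set $A$ of non-negative integers
whose base-$r$ digits lie in a given set $\DC\subseteq\{0,\dots,r-1\}$. We
assume that $0\in\DC$ and $|\DC|\geq2$, and we call $A$ \emph{primitive} if
$\gcd\DC=1$. Put $\dim A=\log|\DC|/\log r$ and
\[
A(N)=\Big\{\sum_{e:\ r^e<N}a_er^e\ \Big|\ a_e\in\DC\Big\},
\]
an initial segment of $A$ of cardinality $\asymp N^{\dim A}$. Write
$e(x)=e^{2\pi ix}$. A non-empty set of integers $C\subseteq[0,N)$ is
\emph{$\sigma$-uniform} if
\[
\sup_{t\in\R}\Big|\frac1{|C|}\sum_{x\in C}e(tx)-\frac1N\sum_{0\leq x<N}e(tx)\Big|
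\leq N^{-\sigma}.
\]
Such sets can be very sparse: for small $\sigma$, most sets of size
$\lceil N^{3\sigma}\rceil$ qualify.

\begin{corollary}[of Theorem \ref{thmA}]\label{corA}
Let $A$ and $B$ be restricted digit sets in multiplicatively independent bases,
with $\gamma=\dim A+\dim B>1$. For every $\sigma>0$ there is $c>0$ such that,
for all large $N$, all $\sigma$-uniform $C\subseteq[0,N)$ and all $z\in\Z$,
the number of solutions to $a+b+x=z$ in $A(N)\times B(N)\times C$ is
\[
\frac{|C|}{N}\Big(\big|\{(a,b)\in A(N)\times B(N)\mid 0\leq z-a-b<N\}\big|
+O(N^{\gamma-c})\Big).
\]
Moreover, $|(A+B)\cap C|\gg_\eps|C|N^{-\eps}$ for every $\eps>0$.
\end{corollary}

For $C=[0,N)$, the last assertion says that $A+B$ has full dimension, a theorem
of Glasscock, Moreira and Richter \cite{GMR}. Sets of polynomial values are not
uniform, but they can be treated as well.

\begin{corollary}[of Theorem \ref{thmB}]\label{corB}
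Let $A$ and $B$ be primitive restricted digit sets in coprime bases, with
$\gamma=\dim A+\dim B>1$. Let $P\in\Z[x]$ have degree $\kappa\geq1$ and
positive leading coefficient.
\begin{enumerate}
\item[(i)] Every large integer $z$ has $\gg z^{\gamma-1+1/\kappa}$
representations $z=a+b+P(m)$ with $a\in A$, $b\in B$ and $m\geq1$.
\item[(ii)] There are $X^{1-o(1)}$ positive integers $m\leq X$ with
$P(m)\in A+B$.
\item[(iii)] For large $N$ there are $\gg N^{0.0259+2/\kappa}$ triples of
positive integers with $n,x^\kappa,y^\kappa\leq N$ and
\[
3\nmid\binom{2n}{n},\qquad 5\nmid\binom{2(n+x^\kappa)}{n+x^\kappa},\qquad
7\nmid\binom{2(n+y^\kappa)}{n+y^\kappa}.
\]
\end{enumerate}
\end{corollary}

For the digits $\{0,1\}$ in bases $3$ and $4$ we have $\gamma=1.1309\ldots$,
so the three summands in (i) have total dimension $1.1309\ldots+1/\kappa$. For
comparison, square root cancellation on the minor arcs settles a ternary
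problem only when the total dimension exceeds $2$.

\subsection{History and context}

Furstenberg's sumset conjecture was proved by Hochman and Shmerkin \cite{HS},
and his intersection conjecture \cite{F} by Shmerkin \cite{S19} and Wu
\cite{W}. The integer counterparts are due to Glasscock, Moreira and Richter
\cite{GMR}, who asked about finer properties of the sumset and about the
position of digit sets relative to polynomial sequences. Corso and Shmerkin
\cite{CS} extended the intersection theorem to any number of bases. That
theorem is our only input from fractal geometry.

Shmerkin \cite{S14} showed that convolving a measure of full dimension with a
measure of power Fourier decay produces a density. In our setting his argument,
together with \cite{S19}, gives the formula in Corollary \ref{corA} for
\emph{almost all} $z$, by Parseval's identity. It cannot reach a prescribed
$z$, because a bounded function may vanish on all of $z-C$. The same gap
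between finite moments and pointwise bounds is familiar for Bernoulli
convolutions. Cheng, Fang, Ma and Zhang \cite{CFMZ} obtain densities in every
$L^q$ with $q<\infty$ for all rational ratios in $(1/2,1)$, while the
continuity criterion of Kittle and Kogler \cite{KK} requires a ratio close
to $1$.

Earlier existence results in several bases need more than the dimension count.
Erd\H{o}s, Graham, Ruzsa and Straus \cite{EGRS} treat two bases under a
thickness condition. Yu \cite{Y1,Y2} uses thickness, or Fourier $\ell^1$ bounds
of the type exploited by Maynard \cite{M}, which hold for large digit sets.
Croot, Mousavi and Schmidt \cite{CMS} and Bloom and Croot \cite{BC} take the
bases very large and allow a small proportion of forbidden digits. Our results
allow no forbidden digits and hold throughout the range predicted by
Pomerance's heuristic. The price is the extra summand. In particular, we do
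not settle Graham's problem.

\subsection{Main results}

Fix pairwise multiplicatively independent bases $r_1,\dots,r_d\geq2$, an
integer $1\leq k<d$, and vectors $v_1,\dots,v_d\in\Z^k$, any $k$ of which are
linearly independent. Sumsets correspond to $k=1$ and intersections to $k=d-1$.
Let $A_h$ be a base-$r_h$ restricted digit set, and let $\mu_N$ be the law of
\[
a_1v_1+\dots+a_dv_d,\qquad a_h\text{ independent and uniform in }A_h(N).
\]
For $f:\Z^k\to\mathbb C$ put $\wh f(t)=\sum_xf(x)e(t\cdot x)$.

\begin{main}\label{thmA}
Suppose $\sum_h\dim A_h>k$. For all $\sigma,K>0$ there is $c>0$ with the
following property. Let $N$ be large, let $\rho$ be a finitely supported
probability measure on $\Z^k$, and let $f:\Z^k\to\mathbb C$ satisfy
\begin{equation}\label{model}
\|f\|_1\leq K,\qquad\|f\|_\infty\leq KN^{-k},\qquad
\|\wh\rho-\wh f\|_\infty\leq N^{-\sigma}.
\end{equation}
Then
\[
\|\rho*\mu_N-f*\mu_N\|_\infty\leq N^{-k-c}.
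\]
\end{main}

The threshold $k$ cannot be lowered. If $\mu_N$ has at most $N^{k-\eps}$ atoms,
delete their negatives from a cube of side $\asymp N$ that contains them. Let
$\rho$ be uniform on what remains and $f$ uniform on the cube. Then
\eqref{model} holds, yet $\rho*\mu_N(0)=0$ and $f*\mu_N(0)\asymp N^{-k}$.
Applied to two copies of the digits $\{0,1,2,3\}$ in base $10$, this example
also shows that independence of the bases is needed.

For the second theorem, fix $P_1,\dots,P_k\in\Z[x]$ of degrees $\kappa_l\geq1$
and constants $0<c_1<c_2$. Let $\rho_N$ be the law of
$(P_1(m_1),\dots,P_k(m_k))$, where the $m_l$ are independent uniform integers in
$[c_1N^{1/\kappa_l},c_2N^{1/\kappa_l}]$. Let $f_N$ be the law of
$(\lfloor P_1(u_1)\rfloor,\dots,\lfloor P_k(u_k)\rfloor)$, where the $u_l$ are
independent uniform real numbers in the same intervals.

\begin{main}\label{thmB}
Suppose that $\sum_h\dim A_h>k$, that the bases are pairwise coprime, that each
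$A_h$ is primitive, and that any $d-1$ of the $v_h$ generate $\Z^k$. Then
\[
\|\rho_N*\mu_N-f_N*\mu_N\|_\infty=o(N^{-k}).
\]
\end{main}

In the language of the circle method, $f_N*\mu_N$ is the singular integral, and
the singular series equals $1$.

\subsection{Overview of the paper}

Section \ref{sec2} collects upper bounds. Section \ref{sec3} contains the new
idea. If the leading digits are conditioned to have a prescribed approximate
sum, then short blocks of them remain nearly independent of the distant past.
We show that such digits add as much entropy as independent digits do, up to
the cost of the conditioning. It follows that their sum cannot concentrate at
finer scales, at any location. In Section \ref{sec4} we use this to carry
Fourier uniformity from scale $N$ down to scale $1$ in boundedly many steps.
Section \ref{sec5} lists some open questions.

\section{Upper bounds for periodic digit systems}\label{sec2}

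We will need to delete digits periodically, so we work with a slightly larger
class of objects. We use the maximum norm on $\R^k$, and $\|t\|$ is the
distance from $t$ to the integer lattice.

\subsection{Digit systems and their slices}

\begin{definition}
A \emph{position} is a pair $(h,e)$ with $1\leq h\leq d$ and $e\geq0$. A
\emph{digit system} assigns to each position a non-empty set
$\DC_{h,e}\subseteq\{0,\dots,r_h-1\}$, periodically in $e$. If $p$ is a period,
its \emph{dimension} is
\[
\gamma=\sum_{h=1}^d\frac1p\sum_{0\leq e<p}\frac{\log|\DC_{h,e}|}{\log r_h}.
\]
The system is \emph{supercritical} if $\gamma>k$. A set $R$ of positions,
periodic in $e$, is \emph{removable} if the system remains supercritical when
the digit sets on $R$ are replaced by $\{0\}$.
\end{definition}

Fix a supercritical system. Implied constants may depend on it, but never on
$N$. List the positions with $r_h^e<N$ in order of decreasing place value
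$r_h^e$, and label them $0,\dots,n-1$. Define
\[
\frac1{\log M}=\sum_h\frac1{\log r_h},\qquad\Delta_i=M^{n-i}.
\]
Position $i$ has place value $\asymp\Delta_i$, and $\Delta_0\asymp N$,
$\Delta_n=1$. Let $W_0,\dots,W_{n-1}$ be independent, with $W_i$ uniform on
$r_h^e\DC_{h,e}v_h$ when $i$ labels $(h,e)$. For a set of labels $I$, let
$\mu_I$ be the law of $\sum_{i\in I}W_i$. Fix $C_0\geq1$ with
$\sum_{i\geq j}|W_i|\leq C_0\Delta_j$ for all $j$. Let $\QC_j$ be the grid of
half-open cubes of side $\Delta_j$.

\begin{lemma}\label{blocks}
For each $b$ there are finitely many removable sets such that, for every $N$,
any $b$ consecutive labels lie in one of them.
\end{lemma}

\begin{proof}
For a large $p$, take in each base $b$ consecutive residue classes of exponents
modulo $p$, in all possible ways. Removing these positions lowers the dimension
by at most $db/p$.
\end{proof}

The next theorem is due to Shmerkin \cite{S19} and Wu \cite{W} when $d=2$.

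\begin{theorem}[{Corso--Shmerkin \cite[Theorem 1.15]{CS}}]\label{slice}
Let $X_1,\dots,X_d\subseteq[0,1]$ be closed sets, invariant modulo $1$ under
multiplication by pairwise multiplicatively independent integers
$g_1,\dots,g_d\geq2$, respectively. Let $\Pi:\R^d\to\R^k$ be linear with all
$k\times k$ minors non-zero. Then every fiber of $\Pi$ meets
$X_1\times\dots\times X_d$ in a set of upper Minkowski dimension at most
$\max(0,\sum_h\dim_{\mathrm H}X_h-k)$.
\end{theorem}

We need a finite version, which follows by Furstenberg's device \cite{F} of
magnifying a well-chosen part of a tree.

\begin{lemma}\label{frost}
For all $\eps>0$, all $0\leq j\leq j+\ell\leq n$ and every cube $Q$ of side
$\Delta_{j+\ell}$,
\[
\mu_{[j,j+\ell)}(Q)\ll_\eps M^{-(k-\eps)\ell}.
\]
\end{lemma}

\begin{proof}
There are $\asymp M^{\gamma\ell}$ digit strings on $[j,j+\ell)$. Put
$\beta=\gamma-k+\eps/2$. If the lemma fails, there are examples with
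$\ell\to\infty$ in which the set $T$ of strings with sum in $Q$ has
$|T|\geq M^{(\beta+\eps/2)\ell}$. Let $T_u$ be the set of strings in $T$ with
prefix $u$, and choose $u$ to maximize $|T_u|M^{\beta|u|}$. Then
$|T_u|\geq M^{\eps\ell/2}$, so $\ell'=\ell-|u|\to\infty$. By maximality, for
each $i\leq\ell'$ at least $M^{\beta i}$ extensions of $u$ by $i$ letters occur
in $T$.

For a string in $T_u$, the digits after $u$ contribute
$\Delta_{j+|u|}\sum_h\lambda_hx_hv_h$ to the sum. Here $x_h\in[0,1]$ is formed
from its base-$r_h$ digits, and $\lambda_h\asymp1$ does not depend on the
string. All the points $\sum_h\lambda_hx_hv_h$ lie within $O(M^{-\ell'})$ of
one point $y=O(1)$.

Pass to a subsequence along which $\lambda_h$ and $y$ converge and the phases
of the periodic digit sets are constant. We may also assume that, for each $i$,
the order of the next $i$ positions and the set of occurring extensions of
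length $i$ stabilize. In the limit we obtain restricted digit Cantor sets $X_h$
in the bases $r_h^p$, of total dimension $\gamma$. By compactness, the fiber
$\{x\in\prod X_h\mid\sum_h\lambda_hx_hv_h=y\}$ meets at least $M^{\beta i}$
cylinders of length $i$, for every $i$. These cylinders lie in boxes with
disjoint interiors and sides $\asymp M^{-i}$. The fiber therefore has upper
Minkowski dimension at least $\beta>\gamma-k$, contrary to Theorem \ref{slice}.
\end{proof}

\subsection{Fourier estimates}

For a probability measure $\nu$ on $\Z^k$ and any cube $B\subseteq\R^k$ of side
$1/\Delta_j$, Plancherel's theorem with a smooth cutoff gives the standard
inequalities
\begin{equation}\label{planch}
\Delta_j^k\int_B|\wh\nu|^2\ll\sum_{Q\in\QC_j}\nu(Q)^2
\ll\Delta_j^k\int_{|t|\leq1/\Delta_j}|\wh\nu|^2.
\end{equation}
If $R$ is removable (possibly empty) and $i\leq j$, then Lemma \ref{frost},
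applied to the system without $R$, yields
\begin{equation}\label{L2}
\int_B|\wh\mu_{[i,j)\setminus R}|^2\leq N^{o(1)}\Delta_i^{-k}.
\end{equation}

The next count is of Erd\H{o}s--Kahane type; compare \cite{S14,BC}. Given an
integer $g\geq2$ and $y\in\R$, call an index $u\geq0$ \emph{active} if
$\|g^uy\|\geq g^{-2}$. We use two elementary facts.
\begin{enumerate}
\item[(F1)] If $\DC\subseteq\Z$ is finite, $|\DC|\geq2$ and $q=\gcd(\DC-\DC)$,
then $\big||\DC|^{-1}\sum_{a\in\DC}e(ax)\big|\leq\exp(-c\|qx\|^2)$ for some
$c>0$.
\item[(F2)] If $u$ is not active, then the base-$g$ digits of $y$ in places
$u+1$ and $u+2$ after the point agree. So if at most $m$ of the indices
$u<\ell$ are active, the first $\ell$ digits form one of at most
$g\sum_{i\leq m}\binom\ell ig^i$ strings.
\end{enumerate}

\begin{lemma}\label{spec}
There is a removable set $R$ with the following property. For every $\eps>0$
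and all sufficiently small $\delta>0$, all $i<j\leq n$ and every cube $B$ of
side $1/\Delta_j$,
\[
\operatorname{vol}\big\{t\in B\ \big|\ |\wh\mu_{[i,j)\cap R}(t)|\geq N^{-\delta}\big\}
\ll_\eps N^\eps\Delta_i^{-k}.
\]
\end{lemma}

\begin{proof}
Since $\gamma>k$, at least $k$ bases, say $r_1,\dots,r_k$, have a position with
two or more digits. Let $p$ be a large multiple of the period, and let $R$
consist of one such residue class of exponents modulo $p$ in each of these
bases.

The numbers $\tau_h=t\cdot v_h$, $h\leq k$, are linear coordinates on $\R^k$,
and each ranges over an interval of length $O(1/\Delta_j)$. Fix $h$ and put
$g=r_h^p$. The base-$r_h$ place values in $[i,j)\cap R$ are $\omega g^u$ for
$0\leq u<\ell$, where $\omega\asymp\Delta_j$ and $\omega g^\ell\asymp\Delta_i$.
By (F1), for $t$ in the set in question, at most $O(\delta\log N)$ of these $u$
are active for $y=q\omega\tau_h$. As $\ell\ll\log N$, (F2) confines $y$ to
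$O(N^{\eps/k})$ intervals of length $g^{-\ell}$ when $\delta$ is small. Hence
$\tau_h$ lies in a set of measure $O(N^{\eps/k}/\Delta_i)$. Take the product
over $h$.
\end{proof}

\section{Entropy of sums of locally independent digits}\label{sec3}

All random variables in this section take finitely many values. We write $H$
for Shannon entropy, $w_I=(w_i)_{i\in I}$, and $\Sigma w_I=\sum_{i\in I}w_i$.

\subsection{Comparison with independent digits}

This subsection does not use the geometry of Section \ref{sec2}. Let
$W_0,\dots,W_{n-1}$ be any independent random variables, each uniform on a set
of at most $C$ points of $\Z^k$. Let $(z,w_0,\dots,w_{n-1})$ be a tuple of
$\Z^k$-valued random variables, independent of the $W_i$, with $w_i$ taking
values in the support of $W_i$. Define the \emph{deficiency}
\[
\df(w_I\mid Y)=H(W_I)-H(w_I\mid Y).
\]
It is non-negative, obeys the chain rule, and is superadditive over disjoint
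sets $I$. We consider a sequence of such objects with $C$ fixed and
$n\to\infty$.

\begin{proposition}\label{compare}
Suppose that for every $b\geq1$,
\begin{equation}\label{local}
\lim_{q\to\infty}\limsup_{n\to\infty}\frac1n\sum_{0\leq j\leq n-qb}\ \frac1q
\sum_{0\leq a<q}\df\big(w_{[j+ab,\,j+(a+1)b)}\mid z,w_{<j}\big)=0.
\end{equation}
Then
\[
H(z+\Sigma w_{<n})\geq H(z+\Sigma W_{<n})-\df(w_{<n}\mid z)-o(n).
\]
\end{proposition}

Nothing is assumed about the law of $z$. We will replace the $W_i$ by the $w_i$
from left to right, as in Lindeberg's method. Hypothesis \eqref{local} makes a
block nearly independent of the distant past only, so we hide the recent past
under almost invariant noise. We then show that, at a suitable scale, hiding it
costs almost nothing. The monotonicity of entropy increments used below is that
of Kaimanovich and Vershik \cite{KV}, and the averaging over scales is in the
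spirit of \cite{HS}.

\begin{proof}
\emph{Step 1: the interpolation.} Fix $\eps>0$ and choose $T$ with
$C\log(1+1/T)\leq\eps$. Define
\[
\zeta_i=W_i'+\sum_{x\in\operatorname{supp}W_i}U_{i,x}\,x,\qquad L_i=\zeta_i-w_i.
\]
Here $W_i'$ is a copy of $W_i$, the $U_{i,x}$ are uniform on $\{1,\dots,T\}$,
and these new variables are independent of each other and of everything else.
The variable $L_i$ is a function of $W_i'$ and the vector
$(U_{i,x}-1_{w_i=x})_x$, whose entries lie in $\{0,\dots,T\}$. By data
processing,
\begin{equation}\label{leak}
H(L_i)-H(\zeta_i)=I(w_i;L_i)\leq C\log(1+1/T)\leq\eps,
\end{equation}
where $I(\,\cdot\,;\,\cdot\,)$ denotes mutual information. For
$0\leq j\leq m\leq n$, put
\[
X(j,m)=\big(z+\Sigma w_{<j}+\Sigma W_{[m,n)},\ L_{<j}\big),\qquad
\Phi(j,m)=H(X(j,m))-H(\zeta_{<j}).
\]
By \eqref{leak},
\begin{equation}\label{ends}
\Phi(0,0)=H(z+\Sigma W_{<n}),\qquad\Phi(n,n)\leq H(z+\Sigma w_{<n})+\eps n.
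\end{equation}

For a pair $X$ of this kind, let $X+y$ be the result of adding $y$ to its first
coordinate. If $y$ is independent of $X$, write
\[
J(X;y)=H(X+y)-H(X)=I(y;X+y).
\]
Adding further independent noise to $X$ cannot increase $J(X;y)$. For
$j\leq j'\leq m\leq m'$ we have
\begin{align}
\Phi(j,m)-\Phi(j,m')&=J\big(X(j,m');\Sigma W_{[m,m')}\big),\label{incm}\\
\Phi(j',m)-\Phi(j,m)&=H\big(w_{[j,j')}\mid X(j,m)\big)
-H\big(w_{[j,j')}\mid X(j',m)\big).\label{incj}
\end{align}
The second identity holds because $(X(j,m),w_{[j,j')},\zeta_{[j,j')})$ and
$(X(j',m),w_{[j,j')})$ determine each other, and $\zeta_{[j,j')}$ is
independent of $(X(j,m),w_{[j,j')})$. In particular, $\Phi$ changes by at most
$\log C$ when either argument changes by $1$.

\emph{Step 2: limiting rates.} Write $\langle a_j\rangle$ for the limit of
$n^{-1}\sum_ja_j$, summed over those $j$ for which $a_j$ is defined. Only
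countably many bounded sequences occur below. Starting from any subsequence, we
may therefore pass to a further one along which all of these limits exist, as
do
\[
\vartheta=\lim\frac{\df(w_{<n}\mid z)}n,\qquad
\Omega=\lim\frac{\Phi(n,n)-\Phi(0,0)}n.
\]
Since $\eps$ is arbitrary, by \eqref{ends} it suffices to prove that
$\Omega\geq-\vartheta$. Set
\[
\alpha_u=\langle\Phi(j+1,j+u)-\Phi(j,j+u)\rangle,\qquad
\beta_u=\langle\Phi(j,j+u)-\Phi(j,j+u+1)\rangle.
\]
Both conditional entropies in \eqref{incj} are non-increasing in $m$, so
$\alpha_u$ converges to some $\alpha$ as $u\to\infty$. Telescoping along the
pairs $(j,j+u)$ gives $\Omega=\alpha_u-\beta_{u-1}$ for every $u\geq1$. Hence
$\beta_u\to\beta:=\alpha-\Omega$, and we must show that
\begin{equation}\label{goal}
\alpha\geq\beta-\vartheta.
\end{equation}
We also define
\[
\Gamma_b=\lim_{u\to\infty}\frac1b
\big\langle J\big(X(j,j+u);\Sigma\zeta_{[j,j+b)}\big)\big\rangle.
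\]
This limit exists by monotonicity, and $0\leq\Gamma_b\leq\log C+C\log T$.

\emph{Step 3: one window.} Let $\ell=qb$ and $m=j+u$, where $u\geq\ell$. Split
$[j,j+\ell)$ into $q$ blocks $I=[i,i+b)$, and put
\[
X_i=X(i,m),\qquad Y_i=X(j,m)+\Sigma\zeta_{[j,i)}.
\]
Since $\zeta_a=w_a+L_a$, for every $y$
\begin{equation}\label{equiv}
X_i+y\quad\text{and}\quad(Y_i+y,\ L_{[j,i)})\quad\text{determine each other.}
\end{equation}
The pair $(X_{j+\ell},w_{[i+b,j+\ell)})$ determines $X_i+\Sigma w_I$, and hence
$Y_i+\Sigma w_I$. The chain rule, applied from the last block to the first,
gives
\begin{equation}\label{back}
H(w_{[j,j+\ell)}\mid X_{j+\ell})\leq\sum_IH(w_I\mid Y_i+\Sigma w_I).
\end{equation}

The variable $Y_i$ is a function of $(z,w_{<j})$ and of noise that is
independent of $(z,w,W_I)$. The relative entropy of the law of
$(z,w_{<j},w_I)$ with respect to that of $(z,w_{<j},W_I)$ equals
$\df(w_I\mid z,w_{<j})$. When this is small, Pinsker's inequality shows that
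$(w_I,Y_i)$ and $(W_I,Y_i)$ are close in total variation. A perturbation of
size $\tau\leq1/2$ in total variation changes the conditional entropy of a
variable with at most $C^b$ values by $O_b(\tau\log(1/\tau))$, whatever the
conditioning variable. (Couple the two laws and condition on the event that
they agree.) Therefore
\begin{equation}\label{swap}
H(w_I\mid Y_i+\Sigma w_I)\leq H(W_I)-J(Y_i;\Sigma W_I)+E_I,
\end{equation}
where $0\leq E_I\leq b\log C$, and $E_I$ tends to $0$ uniformly as
$\df(w_I\mid z,w_{<j})\to0$.

Next we compare $Y_i$ with $X_i$. By \eqref{equiv}, for $y$ independent of
$X_i$,
\[
J(X_i;y)-J(Y_i;y)=H(L_{[j,i)}\mid Y_i+y)-H(L_{[j,i)}\mid Y_i).
\]
The right hand side can only grow when an independent summand is added to $y$.
Since $\Sigma\zeta_I$ contains a copy of $\Sigma W_I$ as an independent summand,
\begin{equation}\label{gap}
J(Y_i;\Sigma W_I)\geq J(X_i;\Sigma W_I)-J(X_i;\Sigma\zeta_I)+J(Y_i;\Sigma\zeta_I).
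\end{equation}
The first term on the right is at least
$J(X(i,i+b);\Sigma W_I)=\Phi(i,i)-\Phi(i,i+b)$. The last term is
$H(Y_{i+b})-H(Y_i)$, so its sum over the blocks is
$J(X_j;\Sigma\zeta_{[j,j+\ell)})$. Finally,
$H(w_{[j,j+\ell)}\mid X_j)\geq H(w_{[j,j+\ell)}\mid z,w_{<j})$. Combining these
facts with \eqref{incj} and \eqref{back}--\eqref{gap}, we get
\begin{align*}
\Phi(j+\ell,m)-\Phi(j,m)\geq{}&-\df(w_{[j,j+\ell)}\mid z,w_{<j})
+\sum_I\big(\Phi(i,i)-\Phi(i,i+b)\big)\\
&-\sum_IJ(X_i;\Sigma\zeta_I)+J(X_j;\Sigma\zeta_{[j,j+\ell)})-\sum_IE_I.
\end{align*}

\emph{Step 4: choice of scale.} Divide by $\ell$, average over $j$, and let
$n\to\infty$ and then $u\to\infty$. By the chain rule and \eqref{local},
\[
\alpha\geq-\vartheta+\frac{\beta_0+\dots+\beta_{b-1}}b-\Gamma_b+\Gamma_{qb}
-o_{q\to\infty}(1).
\]
Let $q\to\infty$, and then let $b\to\infty$ along a sequence on which
$\Gamma_b$ tends to its lower limit. This gives \eqref{goal}.
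\end{proof}

\subsection{Non-concentration at every location}

We return to the supercritical digit system of Section \ref{sec2}. The next
proposition turns a global mean square bound into a statement about each
individual cube of side $\Delta_i$.

\begin{proposition}\label{noncon}
For every $\delta>0$ there is $c>0$ such that the following holds for large
$N$. Let $\delta n\leq i<j\leq n$, let $\rho$ be a finitely supported
probability measure on $\Z^k$, and suppose that $\nu=\rho*\mu_{[0,i)}$ satisfies
\begin{equation}\label{flat}
\sum_{Q\in\QC_j}\nu(Q)^2\leq N^c(\Delta_j/N)^k.
\end{equation}
If $F$ is a union of at most $N^{-\delta}(\Delta_i/\Delta_j)^k$ cubes of
$\QC_j$ and has diameter at most $\Delta_i/\delta$, then
\[
\nu(F)\leq N^{-c}(\Delta_i/N)^k.
\]
\end{proposition}

\begin{proof}
Suppose there are counterexamples with $c\to0$ and $N\to\infty$. Let $y$ have
law $\rho$, independently of the $W_a$. Let $(y',w_{<i})$ have the law of
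$(y,W_{<i})$ conditioned on $y+\Sigma W_{<i}\in F$, and take it to be
independent of $(y,W)$. Write $\bar x=\lfloor x/\Delta_j\rfloor$
coordinatewise, put $z=\overline{y'}$, and let $\KL$ denote relative entropy of
laws. By data processing and the chain rule,
\begin{equation}\label{budget}
\KL(z\,\|\,\bar y)+\df(w_{<i}\mid z)\leq-\log\nu(F)\leq ki\log M+o(n).
\end{equation}

Let $I=[a,a+\ell)\subseteq[0,i)$ and let $R$ be a fixed removable set. Given
$z$, $w_{<a}$ and $w_{I\cap R}$, the sum $\Sigma w_{I\setminus R}$ is confined
to a cube of side $O_\delta(\Delta_{a+\ell})$. Lemma \ref{frost} for the system
without $R$, together with the chain rule, gives
\begin{equation}\label{cost}
\df(w_I\mid z,w_{<a})\geq\df(w_{I\cap R}\mid z,w_{<a})+k\ell\log M-o(\ell)
\end{equation}
as $\ell\to\infty$, uniformly in $a$ and $N$.

We draw two conclusions. First, taking $I=[0,i)$ and $R=\emptyset$, we see from
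\eqref{budget} that $\KL(z\,\|\,\bar y)=o(n)$. Second, for fixed $\ell$, the
left hand side of \eqref{cost} summed over $a$ is at most
$\ell\df(w_{<i}\mid z)$. By \eqref{budget},
\[
\limsup_{N\to\infty}\frac1i\sum_{0\leq a\leq i-\ell}
\df(w_{[a,a+\ell)\cap R}\mid z,w_{<a})=o(\ell).
\]
Sum this over the finitely many sets $R$ of Lemma \ref{blocks}. Superadditivity
of the deficiency then gives \eqref{local}, with $i$ in place of $n$.

Since $F\neq\emptyset$, we have $\Delta_i/\Delta_j\geq N^{\delta/k}$, so
$x\mapsto\bar x$ is injective on the support of each $W_a$ with $a<i$. Thus
Proposition \ref{compare} applies to $z$, $\bar w_a$ and $\bar W_a$. With
\eqref{budget}, it gives
\begin{equation}\label{applied}
H(z+\Sigma\bar w_{<i})\geq H(z+\Sigma\bar W_{<i})-ki\log M-o(n).
\end{equation}

Let $\pi$ and $\bar\nu$ be the laws of $z+\Sigma\bar W_{<i}$ and
$\bar y+\Sigma\bar W_{<i}$. Then
$\KL(\pi\,\|\,\bar\nu)\leq\KL(z\,\|\,\bar y)=o(n)$. The rounding errors total
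$O(n)$, so \eqref{flat} gives $\sum_x\bar\nu(x)^2\leq M^{-kj+o(n)}$. By
Jensen's inequality,
\[
-H(\pi)-2\KL(\pi\,\|\,\bar\nu)=\sum_x\pi(x)\log\frac{\bar\nu(x)^2}{\pi(x)}
\leq\log\sum_x\bar\nu(x)^2.
\]
Hence the right hand side of \eqref{applied} is at least $k(j-i)\log M-o(n)$.
On the other hand, $z+\Sigma\bar w_{<i}$ lies within $O(n)$ of $F/\Delta_j$, so
the left hand side is at most $k(j-i)\log M-\delta\log N+o(n)$. As
$n\asymp\log N$, this is a contradiction.
\end{proof}

\section{Asymptotic formulas for sums and intersections}\label{sec4}

\subsection{Fourier uniform summands}

Theorem \ref{thmA} is the special case of the next result in which the digit
sets do not depend on $e$. As in \cite{S14}, we set aside a few digits to
supply Fourier decay and let the others supply full dimension.

\begin{theorem}\label{general}
The conclusion of Theorem \ref{thmA} holds for every supercritical digit
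system, with $\mu_{[0,n)}$ in place of $\mu_N$.
\end{theorem}

\begin{proof}
Fix a smooth $\psi:\R^k\to[0,1]$ that equals $1$ for $|x|\leq2C_0$ and vanishes
for $|x|\geq4C_0$. Put $\psi_{j,z}(x)=\psi((x-z)/\Delta_j)$. By Poisson
summation,
\begin{equation}\label{bump}
|\wh\psi_{j,z}(t)|\ll\Delta_j^k(1+\Delta_j\|t\|)^{-10k}.
\end{equation}
Let $\eta_j=(\rho-f)*\mu_{[0,j)}$, and consider its largest normalized local
Fourier coefficient,
\[
S_j=\Big(\frac N{\Delta_j}\Big)^k\sup_{z\in\Z^k,\ \theta\in\T^k}
\Big|\sum_x\eta_j(x)\psi_{j,z}(x)e(-\theta\cdot x)\Big|.
\]
Fourier inversion gives $\|\eta_n\|_\infty\leq N^{-k}S_n$, so it suffices to
bound $S_n$ by a negative power of $N$.

Fix an integer $T>\max(1,4k/\sigma)$ and put $j_u=\lfloor un/T\rfloor$. We
prove by induction on $u=1,\dots,T$ that $S_{j_u}$ is at most a negative power
of $N$, uniformly in $\rho$ and $f$. For $u=1$, \eqref{model} and \eqref{bump}
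give
\[
S_{j_1}\ll N^{-\sigma}(N/\Delta_{j_1})^k\ll N^{-\sigma/2}.
\]
Now let $i=j_u$ and $j=j_{u+1}$, and suppose that $S_i\leq N^{-3\eps}$. Take
$R$ and $\delta$ from Lemma \ref{spec} for this $\eps$, with $\delta$ also
small in terms of $T$ and $C_0$. Put $V=(\Delta_i/\Delta_j)^k\asymp N^{k/T}$,
$\nu=\rho*\mu_{[0,i)}$ and $\nu_0=f*\mu_{[0,i)}$. Then $\eta_i=\nu-\nu_0$ and
$|\nu_0|\leq KN^{-k}$.

\emph{Pulling back the test function.} Fix $z$ and $\theta$, and define
\[
G(x)=V\sum_y\mu_{[i,j)}(y)\,\psi_{j,z}(x+y)\,e(-\theta\cdot(x+y)).
\]
By Lemma \ref{frost}, $|G|\leq N^{o(1)}$. Moreover $\psi_{i,z}=1$ on the
support of $G$. For functions $g$ and $\omega$ on $\Z^k$, write
\[
[g]_\omega=\Big(\frac N{\Delta_i}\Big)^k\sum_x\psi_{i,z}(x)g(x)\omega(x).
\]
The quantity to be estimated in $S_j$ is $[G]_{\eta_i}$. From the definition of
$S_i$,
\begin{equation}\label{wiener}
|[g]_{\eta_i}|\leq\|\wh g\|_1S_i,\qquad[1]_\nu\ll1+S_i\ll1.
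\end{equation}

Let $\Lambda=\{t\in\T^k\mid|\wh\mu_{[i,j)\cap R}(t)|\geq N^{-\delta}\}$, and
split $G=G_1+G_2$ with $\wh G_1=1_\Lambda\wh G$. By \eqref{bump},
\[
|\wh G(t)|\ll\Delta_i^k(1+\Delta_j\|t-\theta\|)^{-10k}|\wh\mu_{[i,j)}(t)|.
\]
Summing Lemma \ref{spec} and \eqref{L2} over cubes of side $1/\Delta_j$, we
obtain
\begin{equation}\label{split}
\|\wh G_1\|_1\ll N^\eps,\qquad
\int_{\T^k}|\wh G_2(t)|^2(1+\Delta_j\|t-\theta\|)^{2k}\,dt
\leq N^{-2\delta+o(1)}\Delta_i^k.
\end{equation}
Thus $[G_1]_{\eta_i}\ll N^{-2\eps}$ by \eqref{wiener}, and
$|[G_2]_{\nu_0}|\leq N^{-\delta+o(1)}$ by Cauchy--Schwarz. It remains to bound
$[|G_2|]_\nu$.

\emph{The set on which $G_2$ is large.} Extend $e(\theta\cdot x)G_2(x)$ to
$\R^k$ by taking the inverse Fourier integral over
$\theta+[-\frac12,\frac12]^k$. Sobolev's inequality with $k$ derivatives on
each cube of $\QC_j$, Plancherel's theorem and \eqref{split} give
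\[
\sum_{Q\in\QC_j}\max_{Q\cap\Z^k}|G_2|^2\leq N^{-2\delta+o(1)}V.
\]
Let $F$ be the union of those $Q\in\QC_j$ that contain an integer point at
which $\psi_{i,z}\neq0$ and $|G_2|>N^{-\delta/4}$. It has diameter
$O(\Delta_i)$ and consists of at most $N^{-\delta}V$ cubes. By \eqref{planch},
\eqref{model} and \eqref{L2},
\begin{align*}
\sum_{Q\in\QC_j}\nu(Q)^2&\ll\Delta_j^k\int_{|t|\leq1/\Delta_j}
\big(|\wh f|^2+N^{-2\sigma}|\wh\mu_{[0,i)}|^2\big)\\
&\ll\Delta_j^k\big(N^{-k}+N^{-2\sigma}VN^{-k+o(1)}\big)\ll(\Delta_j/N)^k.
\end{align*}
Proposition \ref{noncon} now gives $[1_F]_\nu\leq N^{-c'}$ for some $c'>0$.

\emph{The contribution of $F$.} Apply \eqref{wiener} to $|G_1|^2$, and use
$\|G_1\|_2^2\leq\|G\|_2^2\leq N^{o(1)}\Delta_i^k$. This gives
\[
[|G_1|^2]_\nu\ll\Delta_i^{-k}\|G_1\|_2^2+\|\wh G_1\|_1^2S_i\leq N^{o(1)}.
\]
Since $|G|\leq N^{o(1)}$, it follows that $[|G_2|^2]_\nu\leq N^{o(1)}$. As
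$\nu\geq0$, Cauchy--Schwarz yields
\[
[|G_2|]_\nu\leq N^{-\delta/4}[1]_\nu+[1_F]_\nu^{1/2}[|G_2|^2]_\nu^{1/2}
\ll N^{-\delta/4}+N^{-c'/2+o(1)}.
\]
All bounds are uniform in $z$, $\theta$, $\rho$ and $f$, so the induction is
complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corA}]
Take $d=2$, $k=1$ and $v_1=v_2=1$. The formula is Theorem \ref{thmA} with
$\rho$ uniform on $C$ and $f$ uniform on $[0,N)$. Reflecting $\rho$ and $f$ and
evaluating at $0$ gives
\[
\frac{\mu_N(C)}{|C|}=\frac{\mu_N([0,N))}N+O(N^{-1-c})\gg\frac1N.
\]
By Lemma \ref{frost}, every atom of $\mu_N$ has mass $O_\eps(N^{-1+\eps})$.
This proves the last assertion.
\end{proof}

\subsection{Polynomial summands}

The measure $\rho_N$ has large Fourier coefficients near rationals. We use a
removable set of digits to suppress them.

\begin{proof}[Proof of Theorem \ref{thmB}]
Put $\kappa=\max\kappa_l$. For $t\in(\mathbb Q/\Z)^k$ of order $q$, let $S(t)$
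be the average of $e(\sum_lt_lP_l(m_l))$ over $m\in(\Z/q\Z)^k$. Hua's bound
\cite[Theorem 7.1]{V}, applied in each coordinate, gives
$S(t)\ll q^{-1/(2\kappa)}$. Each one-dimensional factor of $f_N$ has supremum
and total variation $O(1/N)$. Hence $f_N\ll N^{-k}$ and
\begin{equation}\label{fdecay}
|\wh f_N(\tau)|\ll(N\|\tau\|)^{-1}.
\end{equation}

\emph{The major arcs.} Let $\sigma>0$ be small, and let $\mathcal T$ be the set
of $t\in(\mathbb Q/\Z)^k$ all of whose coordinates have order at most
$N^\sigma$. Then, uniformly in $\tau$,
\begin{equation}\label{arcs}
\wh\rho_N(\tau)=\sum_{t\in\mathcal T}S(t)\wh f_N(\tau-t)+O(N^{-\sigma/(2\kappa)}).
\end{equation}
It suffices to check this in one coordinate. Put $\sigma_0=1/(8\kappa)$. By
Weyl's inequality \cite[Lemma 2.4]{V}, $\wh\rho_N(\tau)$ saves a fixed power of
$N$ unless $\tau$ is within $N^{\sigma_0-1}$ of a rational $t$ of order at most
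$N^{\sigma_0}$. Such a $t$ is unique, and splitting into residue classes gives
\[
\wh\rho_N(\tau)=S(t)\wh f_N(\tau-t)+O(N^{2\sigma_0-1/\kappa}).
\]
If $t\notin\mathcal T$, the main term is negligible by Hua's bound. By
\eqref{fdecay}, the terms of \eqref{arcs} with $\|\tau-t\|>N^{\sigma_0-1}$
total $O(N^{2\sigma-\sigma_0})$. This proves \eqref{arcs}.

\emph{The singular series.} Choose $p$ so large that the set $R$ of positions
with $p\mid e$ is removable, and put $g_h=r_h^p$. Write
$\mu_{R\cap[0,n)}=\mu'*\mu''$, where $\mu'$ comes from the place values below
$\sqrt N$. We claim that, for small $\sigma$,
\begin{equation}\label{series}
\mathcal E:=\sum_{t\in\mathcal T\setminus\{0\}}|S(t)|\,|\wh{\mu'}(t)|=o(1).
\end{equation}
Let $a(t)$ be the number of pairs $(h,u)$ such that $g_h^u<\sqrt N$ and $u$ is
active for $t\cdot v_h$ in base $g_h$. By (F1) and primitivity,
$|\wh{\mu'}(t)|\leq\exp(-c_0a(t))$ for some $c_0>0$.

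Let $t\neq0$ have order $q$, and take a prime dividing $q$. It divides at most
one base, and the vectors $v_h$ of the other bases generate $\Z^k$. So the
prime divides the order of $t\cdot v_h$ for some $h$ for which it does not
divide $g_h$. For this $h$,
\begin{equation}\label{never}
\|g_h^u\,t\cdot v_h\|\geq1/q\qquad\text{for all }u\geq0.
\end{equation}
At an inactive index the next value of this norm is $g_h$ times larger, so
every run of inactive indices has length $O(\log q)$. Thus, if
$q\leq\exp((\log N)^{1/3})$, then $a(t)\gg(\log N)^{2/3}$. There are only
$\exp(O((\log N)^{1/3}))$ such $t$, and they contribute $o(1)$ to $\mathcal E$.

Now consider $Y\leq q<2Y$, where $\exp((\log N)^{1/3})\leq Y\leq N^{k\sigma}$.
There are $O(Y^{k+1})$ such $t$, so those with $c_0a(t)\geq(k+2)\log Y$
contribute $O(1/Y)$. Take any other $t$. For each $h$, the indices $u$ with
$g_h^u<\sqrt N$ contain $\gg1/\sigma$ disjoint intervals of length
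$\lceil3\log Y/\log g_h\rceil$. One of them, starting at $u_h$ say, contains
only $O(\sigma\log Y)$ active indices. By (F2), if $\sigma$ is small, the
corresponding string of digits has $O(Y^{1/(4\kappa d)})$ possible values. The
string determines $g_h^{u_h}t\cdot v_h$ modulo $1$, because distinct rationals
of order below $2Y$ are more than $Y^{-3}$ apart. These $d$ residues and the
$u_h$ determine $t$, by \eqref{never} applied to the difference of two
candidates. Hence there are $O((\log N)^dY^{1/(4\kappa)})$ such $t$, and they
contribute $O((\log N)^dY^{-1/(4\kappa)})$. Summing over dyadic $Y$ proves
\eqref{series}.

\emph{The model.} Put $\rho=\rho_N*\mu'*\mu''$, $f_t(x)=f_N(x)e(-t\cdot x)$, and
\[
f=f_N*\mu'*\mu''+\sum_{t\in\mathcal T\setminus\{0\}}S(t)\wh{\mu'}(t)\,f_t*\mu''.
\]
The sum over $t$ has $\ell^1$ norm at most $\mathcal E$ and supremum
$O(\mathcal EN^{-k})$. Since $\wh{\mu'}$ has Lipschitz constant $O(\sqrt N)$,
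\eqref{fdecay} gives
$\wh f_N(\tau-t)\big(\wh{\mu'}(\tau)-\wh{\mu'}(t)\big)\ll N^{-1/2}$. Together
with \eqref{arcs}, this shows that
\[
\|\wh\rho-\wh f\|_\infty\ll N^{-\sigma/(2\kappa)}+N^{2k\sigma-1/2}.
\]
Theorem \ref{general}, applied to the system without $R$, now yields
\[
\rho_N*\mu_N=f*\mu_{[0,n)\setminus R}+O(N^{-k-c})
=f_N*\mu_N+O(\mathcal EN^{-k}+N^{-k-c}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
In each case we take $c_1$ small and $c_2$ large.

For (i), take $v_1=v_2=1$, and choose $N\asymp z$ so that
$A(N)+B(N)\subseteq[0,z/2]$. Then $f_N\gg1/N$ on $[z/2,z]$, so
$f_N*\mu_N(z)\gg1/N$. Apply Theorem \ref{thmB} and multiply by the number
$\asymp N^{\gamma+1/\kappa}$ of triples $(a,b,m)$.

For (ii), use $-P$ and choose $N\asymp X^\kappa$ with $c_2N^{1/\kappa}\leq X$.
With probability at least $1/2$ the leading digit of $a$ is non-zero, and then
$a+b\asymp N$. Thus $f_N*\mu_N(0)\gg1/N$, and so the average of $\mu_N(P(m))$
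over $m$ is $\gg1/N$. Each term is at most $N^{-1+o(1)}$ by Lemma \ref{frost},
so $X^{1-o(1)}$ of the terms are non-zero.

For (iii), let $A_1,A_2,A_3$ consist of the integers with all digits below
$p/2$ in the bases $p=3,5,7$. By Kummer's theorem, these are the $n$ with
$p\nmid\binom{2n}n$. Their dimensions sum to $2.0259\ldots>2$. Take
$v_1=(1,1)$, $v_2=(-1,0)$, $v_3=(0,-1)$ and $P_1(m)=P_2(m)=m^\kappa$. Then
$\rho_N*\mu_N(0)$ is the probability that $a_2=a_1+m_1^\kappa$ and
$a_3=a_1+m_2^\kappa$. Prescribing boundedly many leading digits shows that,
with probability $\gg1$, we have $a_1\leq N/14$ and $a_2,a_3\in[N/7,7N]$. Hence
$f_N*\mu_N(0)\gg N^{-2}$, and Theorem \ref{thmB} gives
$\gg N^{0.0259+2/\kappa}$ solutions. Only $O(N^{2/\kappa})$ of them have
$a_1=0$. Rescaling $N$ by a constant finishes the proof.
\end{proof}

\section{Open directions}\label{sec5}

\subsection{Removing the extra summand}

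The measure $\rho$ serves to suppress frequencies that have few non-zero digits
in every base at once. For dilated Cantor measures such frequencies do occur,
and they can make the convolution singular \cite{NPS}. Proposition
\ref{compare} has an error of $o(n)$ and cannot detect a single one of them. A
new arithmetic argument therefore seems necessary for the following question,
which contains Graham's problem; compare \cite[Conjecture 1]{BC}.

\begin{question}
Let $A_1,\dots,A_d$ be primitive restricted digit sets in pairwise coprime
bases, with $\sum_h\dim A_h>d-1$. Is $A_1\cap\dots\cap A_d$ infinite?
\end{question}

\subsection{Other summands and smaller digit sets}

Our induction starts from the bounded model $f$ in \eqref{model}, and it makes
no use of the size of the extra summand.

\begin{question}
Let $X,Y\subseteq[0,1]$ be restricted digit Cantor sets in multiplicatively
independent bases, with $\dim X+\dim Y>1$. Does $X+Y+Z$ contain an interval for
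every compact set $Z$ of positive Fourier dimension?
\end{question}

\begin{question}
Does Corollary \ref{corB}(i) hold under the weaker assumption
$\dim A+\dim B+1/\kappa>1$?
\end{question}

\end{document}
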